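\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath}
\usepackage[mathscr]{eucal}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\on}{\operatorname}
\newcommand{\mc}{\mathcal}
\newcommand{\wt}{\widetilde}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Och}{\Omega^{\mathrm{ch}}}
\newcommand{\Ochg}{\Omega^{\mathrm{ch},g}}
\newcommand{\bO}{\boldsymbol{\Omega}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\orb}{\mathrm{orb}}
\newcommand{\gr}{\on{gr}}

\begin{document}

\title{Chiral de Rham Complex and the McKay Correspondence}
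\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let a finite group $G$ act on a smooth complex variety $X$ with
symplectic stabilizers, and let $\pi:Y\to X/G$ be a projective crepant
resolution. We show that the derived direct image of the chiral de Rham
complex of $Y$ is a perverse sheaf, as is the sum of the twisted sectors
of Frenkel and Szczesny, and that the two have filtrations with
isomorphic associated graded objects. This lifts the McKay
correspondence for elliptic genera from Euler characteristics to sheaves
and to individual cohomology groups. For quotients of vector spaces and
abelian varieties we obtain a spectral sequence from the orbifold space
of states to the chiral de Rham cohomology of $Y$. For Hilbert schemes of
points on any projective surface we obtain Morse inequalities refining
the formula of Dijkgraaf, Moore, Verlinde and Verlinde, and a new proof
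of that formula.
\end{abstract}

\maketitle

\section{Introduction}

The chiral de Rham complex $\Och_Y$ of \cite{MSV} is a sheaf of vertex
superalgebras on a smooth complex variety $Y$. Its cohomology serves as a
model for the space of states of the half-twisted sigma model with target
$Y$. For a finite group $G$ acting on a smooth variety $X$, Frenkel and
Szczesny \cite{FS} constructed twisted sectors $\Ochg_X$ and proposed
\[
\mathscr{H}=\bigoplus_{[g]}H^*(X,\Ochg_X)^{C(g)}
\]
as the corresponding space for the orbifold. If $\pi:Y\to X/G$ is a
crepant resolution, the two models are expected to be deformations of one
another. One therefore wants a McKay correspondence relating
$\mathscr{H}$ to $H^*(Y,\Och_Y)$.

Borisov and Libgober \cite{BL} proved that the two spaces have the same
graded Euler characteristic. Their theorem includes the formula of
\cite{DMVV} for the elliptic genera of Hilbert schemes, and Waelder
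\cite{Wa} proved its equivariant form. The spaces themselves are not
isomorphic, even for a Kummer surface. The dimensions of the individual
cohomology groups are recorded by the Hodge-elliptic genus of Kachru and
Tripathy \cite{KT} and by its chiral version due to Wendland \cite{We},
who proposed that $H^*(Y,\Och_Y)$ is the generic space of states. On this
view it should be obtained from $\mathscr{H}$ by cancelling states in
adjacent degrees. For K3 surfaces the groups have been computed
explicitly \cite{So,We}. In higher dimension and positive conformal
weight we know of no earlier comparison beyond Euler characteristics.

In this paper we give such a comparison, at the level of sheaves, for all
projective crepant resolutions of quotients with symplectic stabilizers.
This class includes the Hilbert schemes of points on arbitrary surfaces
and the generalized Kummer varieties. Place each twisted sector in
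cohomological degree equal to its fermionic shift, push it forward to
$X/G$, and take invariants. Call the resulting complex $\bO_{\orb}$. Let
$\bE_{\orb}$ be the complex obtained in the same way from the vector
bundles $\gr\Ochg_X$. We show (Theorem \ref{main}) that $R\pi_*\Och_Y$
and $\bO_{\orb}$ are perverse sheaves, and that in each conformal weight
they have finite filtrations for which
\begin{equation}\label{intro1}
\gr R\pi_*\Och_Y\;\cong\;\bE_{\orb}\;\cong\;\gr\bO_{\orb}.
\end{equation}
So the twisted sectors can be found inside the untwisted chiral de Rham
complex of the resolution. In particular there is a spectral sequence
\begin{equation}\label{intro2}
\mathbb{H}^*(X/G,\bE_{\orb})\;\Longrightarrow\;H^*(Y,\Och_Y).
\end{equation}
When $X$ is a vector space with a linear action, or an abelian variety,
its first term is exactly $\mathscr{H}$. For Calabi--Yau quotients of
abelian varieties we also compare the multiplicities of the simple
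$N=2$ modules on the two sides.

For projective $X$ it follows that the Hodge-elliptic genus of the
orbifold exceeds that of $Y$ by $(1+u)$ times a series with non-negative
coefficients, where $u$ counts cohomological degree. For Hilbert schemes
the orbifold side is an explicit infinite product. At $u=-1$ we recover
the theorem of \cite{BL} for these resolutions. That theorem is not used
in our proof, and neither is weak factorization.

The proof has two parts. First we filter the direct image of a tensor
bundle on $Y$ by intermediate extensions of bundles on the strata of
$X/G$. Each of these bundles is determined by a representation of a
reductive group. The model for this step is the use of semismallness by
G\"ottsche and Soergel \cite{GS} and by Kaledin \cite{Ka}, with
constructible sheaves replaced by perverse coherent sheaves \cite{AB}.
Direct images under the Springer resolution were studied in this way by
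Bezrukavnikov \cite{Bez}, and Dumanski \cite{Du} has developed perverse
coherent sheaves on general symplectic singularities. Second, we
determine the representations. By induction the difference between the
two sides is supported at a point, and a modular invariance argument, of
the kind used by Liu \cite{Li} for rigidity theorems, shows that it
vanishes. Modular transformations produce twisted sectors of $Y$ itself,
so we prove \eqref{intro1} for these as well.

We do not compare the vertex algebra products. Also, for general $X$ the
twisted sectors enter \eqref{intro2} through their associated graded
bundles, and we do not prove that $\mathscr{H}$ can be taken as the first
term.

\section{Twisted Sectors and Resolved Orbifolds}

Varieties are complex and quasi-projective, and sheaves are taken in the
Zariski topology.

\subsection{Filtration on $\Ochg_X$}\label{filt}

Let $g$ be an automorphism of finite order of a smooth variety $X$. On a
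component $X^g_\alpha$ of the fixed locus write
$TX=\bigoplus_{0\le\lambda<1}T_\lambda$, where $g$ acts on $T_\lambda$ by
$e^{2\pi i\lambda}$. The fermionic shift is
$\iota(g,\alpha)=\sum\lambda\on{rk}T_\lambda$. The sheaf $\Ochg_X$ of
\cite{FS} is supported on $X^g$ and is graded by conformal weight $k$ and
fermionic charge $p$. We call $(k,p)$ the bidegree. In special formal
coordinates at a point, a section is expanded in the generators
$a^i_n,b^i_n,\phi^i_n,\psi^i_n$ of the twisted Fock module.

Give $b,\phi$ \emph{dilation degree} $1$ and $a,\psi$ dilation degree
$-1$. This is the grading by the dilations of the formal disc. A change
of coordinates with trivial linear part therefore acts as the identity
plus terms which raise the degree. Hence the sections whose expansion at
every point has degree $\ge w$ form a subsheaf which does not depend on
the coordinates. In \'etale coordinates it consists of sums of functions
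of the $b^i_0$ times monomials of degree $\ge w$ in the other generators.
This filtration is finite in each bidegree. Its associated graded sheaf
on $X^g_\alpha$ is the bundle of \cite[\S4]{FS},
\begin{equation}\label{Eg}
E^g_\alpha=y^{\iota(g,\alpha)}\bigotimes_{\lambda}\bigotimes_{l\ge1}
\Lambda_{yq^{l-1+\lambda}}T^*_\lambda\otimes
\Lambda_{y^{-1}q^{l-\lambda}}T_\lambda\otimes
\on{Sym}_{q^{l-1+\lambda}}T^*_\lambda\otimes
\on{Sym}_{q^{l-\lambda}}T_\lambda .
\end{equation}
Here $q^ky^p$ marks the bidegree, and the factor $\on{Sym}_{q^0}T_0^*$ is
omitted. For $g=1$ we write $E_X$, with components $E_{X,k,p}$.

Call $X$ \emph{flat} if it is a vector space or an abelian variety and
the automorphisms under consideration are affine. Then we may use
translation invariant formal coordinates, all changes of coordinates are
linear, and the filtration splits equivariantly.

Suppose that $g$ preserves a symplectic form on the tangent space at each
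fixed point. Then $\iota(g,\alpha)=\frac12\on{codim}X^g_\alpha$ is an
integer, and we put
\[
\bO^g_X=\bigoplus_\alpha\Ochg_X|_{X^g_\alpha}[-\iota(g,\alpha)],\qquad
\bE^g_X=\bigoplus_\alpha E^g_\alpha[-\iota(g,\alpha)].
\]

\subsection{Resolved orbifolds}

\begin{definition}
A \emph{resolved orbifold} $(X,G,h,Y)$ consists of a smooth irreducible
variety $X$, a finite group $G\subset\on{Aut}X$, an automorphism $h$ of
$X$ of finite order normalizing $G$, and a projective crepant resolution
$\pi:Y\to M=X/G$ to which $h$ lifts. We require that for every $x\in X$
the stabilizer of $x$ in $\wt G=\langle G,h\rangle$ preserve a symplectic
form on $T_xX$.
\end{definition}

Only the coset $hG$ matters, and the case of the introduction is $h=1$.
Let $\rho:X\to M$ be the quotient map, and set
\[
\bO^h_{\orb}=\Big(\rho_*\bigoplus_{g\in hG}\bO^g_X\Big)^G,\qquad
\bE^h_{\orb}=\Big(\rho_*\bigoplus_{g\in hG}\bE^g_X\Big)^G .
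\]
These complexes are supported on the fixed locus $M^h$. When $h=1$ we
omit it from the notation. Then $\mathbb{H}^*(M,\bO_{\orb})=\mathscr{H}$,
and we denote the part of degree $j$ by $\mathscr{H}^j$.

Put $c(x)=\frac12\on{codim}(T_xX)^{\wt G_x}$. The set $\{c(x)\ge c\}$ is
closed of codimension at least $2c$. Let $Z_c\subset M$ be its image, and
let $S_c=Z_c\setminus Z_{c+1}$. The stratum $S_c$ is smooth, and
$S_c\cap M^h$ is a union of its connected components.

\section{Linear Models}

\subsection{Local form of the resolution}

Let a finite group $\Gamma$ act on a smooth variety $U$, and let
$s\in\Gamma$ have order $r$. For $a\ge0$ let $J_{s,a}\subset\mc O_U$ be
the ideal of functions which vanish to order $\ge a$ on every arc
$\gamma(\epsilon)$ with
$\gamma(e^{2\pi i/r}\epsilon)=s\gamma(\epsilon)$. Near a point of $U^s$
choose \'etale coordinates with $x_j\circ s=e^{2\pi im_j/r}x_j$ and
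$0\le m_j<r$. Then $J_{s,a}$ is generated by the monomials
$\prod x_j^{e_j}$ with $\sum m_je_j\ge a$. For a class function
$a:\Gamma\to\Z_{\ge0}$ with $a(1)=0$, put
\[
I_a=\Big(\bigcap_sJ_{s,a(s)}\Big)^\Gamma\subset\mc O_{U/\Gamma}.
\]
This ideal is compatible with equivariant \'etale maps which preserve
stabilizers, and with products by a smooth variety.

\begin{definition}
A \emph{linear model} is a resolved orbifold $\sV=(V,\Gamma,h,Y)$ in
which $\wt\Gamma=\langle\Gamma,h\rangle$ acts linearly on a vector space
$V$, and $Y$ is the blowup of an ideal $I_a$. We denote by $N_\sV$ the
group of linear automorphisms of $V$ which normalize $\Gamma$ and
$h\Gamma$ and lift to $Y$.
\end{definition}

The centralizer of $\wt\Gamma$ in $GL(V)$ preserves $I_a$. It is a
product of general linear groups and has finite index in $N_\sV$. Thus
$N_\sV$ is reductive and contains the dilations. Let $V'$ be the
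invariant complement of $V^{\wt\Gamma}$, and put $c_\sV=\frac12\dim V'$.
Since $I_a$ is pulled back from $V'/\Gamma$, we have
\begin{equation}\label{product}
Y=V^{\wt\Gamma}\times Y'
\end{equation}
for a linear model $(V',\Gamma,h,Y')$.

Now let $(X,G,h,Y)$ be any resolved orbifold, and let $\rho(x)\in M^h$.
Change $h$ within its coset so that it fixes $x$. Put $V=T_xX$ and
$\Gamma=G_x$, so that $\wt\Gamma=\wt G_x$. There are an invariant
neighborhood $U$ of $x$ and an equivariant \'etale map $e:U\to V$ with
$e(x)=0$ and $de_x=1$. Shrink $U$ so that $U\to X$ and $e$ preserve
stabilizers and every $U^s$ is irreducible. Then $U/\Gamma$ is \'etale
over both $M$ and $V/\Gamma$. We call $e$ a \emph{chart}.

\begin{lemma}\label{chart}
There is a linear model $\sV_x=(V,\Gamma,h,Y_x)$ such that $Y$ and $Y_x$
have the same pullback to $U/\Gamma$.
\end{lemma}

\begin{proof}
Since $M$ is $\mathbb{Q}$-factorial, there is an effective exceptional
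divisor $D$ on $Y$ such that $-D$ is $\pi$-ample \cite[Lemma 2.62]{KM}.
After replacing $D$ by a multiple, $Y$ is the blowup of
$\pi_*\mc O(-D)$. The pullback of this ideal to $U/\Gamma$ is defined by
lower bounds on the orders along crepant divisors. Each of these lies
over a crepant divisor of $V/\Gamma$. By \cite[Theorem 1.4 and \S2.8]{IR}
the latter are given by the monomial valuations with weights $(m_j)$
attached to the elements $s\in\Gamma$ of fermionic shift one. As
$e^{-1}(V^s)=U^s$ is irreducible, each such valuation has exactly one
extension with center on $U$. Hence the ideal on $U/\Gamma$ is $I_a$ for
some $a$.

Let $Y_x$ be the blowup of $I_a$ on $V/\Gamma$. By \'etale descent, over
a neighborhood of $0$ it is smooth and crepant and $h$ lifts to it. Using
dilations we see that the same holds everywhere.
\end{proof}

By an \emph{isomorphism of germs} of resolved orbifolds, at points
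$m\in M^h$ and $m'\in (M')^{h'}$, we mean an isomorphism of
henselizations which intertwines $h$ with $h'$ and identifies the
resolutions.

\begin{lemma}\label{germ}
An isomorphism of germs lifts to an isomorphism of the henselizations
$(X,x)\to(X',x')$, unique up to $G_x$. Its differential, which we call
the linear part, is an isomorphism $\sV_x\to\sV_{x'}$.
\end{lemma}

\begin{proof}
The group $G_x$ acts freely in codimension one. By purity of the branch
locus, $(X,x)$ is the normalization of $(M,m)$ in the universal cover of
its smooth locus. This gives the lift, and shows that it carries $G_x$
and $hG_x$ to their counterparts. Using charts, assume that both sides
are linear models. The lift and its differential then induce the same
isomorphism $\Gamma\to\Gamma'$, so they pull $I_{a'}$ back to the same
ideal. Hence the differential identifies the resolutions near $0$, and
everywhere by dilation.
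\end{proof}

In particular $\sV_x$ does not depend on the chart. We call the $\sV_x$
the linear models of $X$. By \eqref{product} the isomorphism class of
$\sV_x$ is locally constant on $S_c\cap M^h$, so only finitely many
classes occur. Every linear model of $\sV_x$ is also one of $X$, since
any point of $V$ can be dilated into the image of a chart.

\subsection{Dimensions of fibers}

We need the following form of the semismallness of symplectic
resolutions \cite{Ka}.

\begin{lemma}\label{small}
The automorphism $h$ preserves a symplectic form on the tangent space at
each point of $Y^h$. If $F$ is a component of $Y^h$ of codimension
$2\iota$, and $m\in S_c\cap\pi(F)$, then
$\dim(F\cap\pi^{-1}(m))\le c-\iota$.
\end{lemma}

\begin{proof}
By Lemma \ref{chart} and \eqref{product} we may work in a linear model of
dimension $2c$, with $m=0$. A $\wt\Gamma$-invariant symplectic form on
$V$ extends to a regular form $\omega$ on $Y$ \cite[Proposition 2.4]{Be}.
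It is $h$-invariant, and it is non-degenerate because $\pi$ is crepant.
So $F$ is symplectic of dimension $2c-2\iota$.

An irreducible component of $F\cap\pi^{-1}(0)$ is projective and stable
under dilations. On an equivariant resolution of it, the dilations act
trivially on holomorphic $2$-forms, while they act on $\omega$ with
weight $2$. Hence the component is isotropic.
\end{proof}

\section{Perverse Sheaves}

\subsection{The $t$-structure}

Call a bounded complex $K$ of sheaves on $M$ \emph{perverse} if, for
every $c\ge0$,
\begin{equation}\label{perv}
\on{Supp}\mc H^c(K)\subset Z_c,\qquad \mc H^j_{Z_c}(K)=0\quad\text{for }j<c.
\end{equation}
Here $\mc H^j_{Z_c}$ denotes local cohomology. These complexes form the
heart of the $t$-structure glued from the standard $t$-structures on the
$S_c$, shifted so that their hearts lie in degree $c$ \cite[\S1.4]{BBD}.
In particular they form an abelian category.

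We use this construction both for $\mc O_M$-modules and for sheaves of
vector spaces. The forgetful functor is exact, since \eqref{perv} does
not involve the module structure. A complex of $\mc O_M$-modules is
called coherent if its cohomology sheaves are coherent. Flat pullback,
with the induced stratification, preserves coherent perverse complexes
and their exact sequences.

\begin{lemma}\label{push}
Let $\mc E$ be a vector bundle on a component $F\subset Y^h$ of
codimension $2\iota$. Then $R\pi_*\mc E[-\iota]$ is perverse.
\end{lemma}

\begin{proof}
By Lemma \ref{small}, the stalks of $R^j\pi_*\mc E$ on $S_c$ vanish for
$j>c-\iota$. This gives the first condition. The same lemma shows that
$F\cap\pi^{-1}(Z_c)$ has codimension at least $c-\iota$ in the smooth
variety $F$. Hence
$R\Gamma_{Z_c}R\pi_*\mc E=R\pi_*R\Gamma_{\pi^{-1}Z_c}\mc E$ lies in
degrees $\ge c-\iota$.
\end{proof}

\subsection{The sheaves $L_\sV(R)$}

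Let $\sV=(V,\Gamma,h,Y_\sV)$ be a linear model of $X$. Consider the locus
of points $x$ with $\sV_x\cong\sV$. The closure $\Sigma$ of a connected
component of this locus is a component of the fixed set of its generic
stabilizer. So $\Sigma$ is smooth, of codimension $2c_\sV$. Let $X_\sV$
be the disjoint union of these closures.

The isomorphisms $\sV\to\sV_x$ form a principal $N_\sV$-bundle over a
dense open subset of $\Sigma$, and this bundle extends to $\Sigma$.
Indeed, the linear isomorphisms $V\to T_xX$ which carry $\Gamma$ and
$h\Gamma$ onto the corresponding subsets of the generic stabilizer form a
principal bundle on all of $\Sigma$. Its group contains $N_\sV$ with
finite index. A reduction to $N_\sV$ is therefore a section of a finite
\'etale cover, and such a section extends from a dense open subset.

A finite-dimensional representation $R$ of $N_\sV/\Gamma$ thus gives a
$G$-equivariant vector bundle $\mc R$ on $X_\sV$. Put
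\[
L_\sV(R)=(\rho_*\mc R)^G[-c_\sV].
\]
If $\sV$ is not a linear model of $X$, we set $L_\sV(R)=0$. For
$c>c_\sV$ the preimage of $Z_c$ in $X_\sV$ has codimension at least
$2(c-c_\sV)$. Since $\rho$ is finite and $c_\sV+2(c-c_\sV)>c$, we get
\begin{equation}\label{depth}
\mc H^j_{Z_c}(L_\sV(R))=0\qquad\text{for }j\le c,\quad c>c_\sV.
\end{equation}
In particular $L_\sV(R)$ is perverse.

For $g\in hG$, every component of $X^g$ is one of the varieties $\Sigma$,
and its fermionic shift is $c_\sV$. Collecting the sectors which live on
the same $\Sigma$, we obtain in each bidegree
\begin{equation}\label{orbsum}
\bE^h_{\orb}=\bigoplus_\sV L_\sV(R^{\orb}_\sV),\qquad
R^{\orb}_\sV=\Big(\bigoplus_{g\in h\Gamma,\ V^g=V^{\wt\Gamma}}
E^g|_0\Big)^\Gamma .
\end{equation}
Here $E^g|_0$ is the fiber of \eqref{Eg} at $0\in V$.

\section{Filtration on the Direct Image}

Fix a resolved orbifold. Let $\mathfrak C$ be the finite collection
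consisting of it and of representatives of its linear models. Let $\mc E$
be a sum of finitely many components of $\bE^h_Y$, each homogeneous for
the bidegree and the dilation degree. Then $P=R\pi_*\mc E$ is defined on
every member of $\mathfrak C$, and is coherent and perverse. We will
filter it on all members at once.

\subsection{Correspondences}

A \emph{correspondence} between two members of $\mathfrak C$, over a
smooth variety $B$, is a diagram of \'etale $B$-morphisms
\[
M\times B\longleftarrow T\longrightarrow M'\times B
\]
with the following properties. There is an automorphism of $T$ which
covers $h$ and $h'$, and whose fixed set is the preimage both of $M^h$
and of $(M')^{h'}$. The two stratifications have the same pullback to
$T$, and so do the two resolutions.

Let $f,f'$ be the flat maps from $T$ to $M,M'$, and let $Y_T$ be the
resolution of $T$. The relative tangent bundle of $Y_T$ over $B$ is the
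pullback of both $TY$ and $TY'$. Flat base change therefore gives an
isomorphism
\[
\varphi_T:f^*P\overset{\sim}{\longrightarrow}f'^*P .
\]
These isomorphisms are compatible with composition of correspondences and
with \'etale localization on $T$. They are also compatible with
restriction to a point of $B$, because $T$ and $Y_T^h$ are flat over $B$.

A family of coherent perverse subobjects of $P$, one on each member of
$\mathfrak C$, is called \emph{natural} if all the $\varphi_T$ preserve
it. We use the same term over the open sets $M\setminus Z_c$. A quotient
of one natural subobject by another inherits isomorphisms $\varphi_T$.
They are uniquely determined by those of $P$, so they have the same
compatibilities. We call such a quotient a natural subquotient.

\begin{lemma}\label{stratum}
Let $\mc F[-c]$ be a natural subquotient of $P$ over
$M\setminus Z_{c+1}$, where $\mc F$ is a coherent sheaf supported on
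$S_c$. It has a finite natural filtration whose quotients are
restrictions of sheaves $L_\sV(R)$ with $c_\sV=c$. The pairs $(\sV,R)$
are the same for all members of $\mathfrak C$, and on a linear model
$\sW$ the identifications are $N_\sW$-equivariant.
\end{lemma}

\begin{proof}
Filter $\mc F$ by the powers of the ideal of $S_c$, and split the
quotients according to the linear model. We may then assume that $\mc F$
is a module on the reduced locus $S\subset S_c$ with a given linear model
$\sV$. Every isomorphism of germs comes from a correspondence over a
point. It therefore induces an isomorphism between the fibers of $\mc F$,
compatibly with composition.

Let $R$ be the fiber of $\mc F$ at the origin of $\sV$. An automorphism
$\gamma$ of the germ at the origin acts on $R$ by an operator
$A(\gamma)$. The action of $N_\sV$ on $V/\Gamma$ is a correspondence over
$B=N_\sV$. Hence $A$ restricts to an algebraic representation of
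$N_\sV/\Gamma$. Write $R=\bigoplus R_w$, where the dilation by $t$ acts
on $R_w$ by $t^w$.

We claim that $A(\gamma)$ preserves each $R_{\le w}$, and acts on the
quotients $R_w$ through the linear part of $\gamma$. By Lemma \ref{germ}
we may assume that the linear part is the identity. The lift of $\gamma$
then commutes with $\wt\Gamma$. Represent it by equivariant \'etale maps
$e_1,e_2:U\to V$ which preserve stabilizers and have the same single
point over $0$. Form the deformation to the normal cone
\[
\wt U=\{(v,t,x)\in V\times\mathbb{A}^1\times U:\ e_1(x)=tv\}.
\]
The maps $(v,t)$ and $(e_2(x)/t,t)$ from $\wt U$ to
$V\times\mathbb{A}^1$ are regular, \'etale and equivariant, and they
preserve stabilizers. So they pull $I_a$ back to the same ideal, and
$\wt U/\Gamma$ is a correspondence over $\mathbb{A}^1$. Its germ at
$v=0$ is $t^{-1}\gamma t$ for $t\ne0$, and the identity for $t=0$. Thus
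$A(t)^{-1}A(\gamma)A(t)$ is a polynomial in $t$ with constant term $1$.
This proves the claim.

For $m\in S$ choose an isomorphism of the germ at $m$ with the germ of
$\sV$. It gives a filtration on the fiber of $\mc F$ at $m$. Together
with its linear part, it identifies the quotients with the fibers of
$L_\sV(R_w)[c]$. By the claim, neither the filtration nor the
identification depends on the choice. So the filtration is preserved by
correspondences, and the identification is equivariant.

It remains to see that both are algebraic in $m$. Take a chart
$e:U\to V$ and put $B=U^{\wt\Gamma}$, which is \'etale over $S$. The map
$(x,b)\mapsto(e(x)-e(b),b)$ makes $(U/\Gamma)\times B$ a correspondence
between $M$ and $V/\Gamma$. Restricting $\varphi_T$ to the section $x=b$
identifies the pullback of $\mc F$ with $R\otimes\mc O_B$. In this
trivialization the filtration is constant, and the linear parts $de_b$
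are regular in $b$. The lemma follows by \'etale descent.
\end{proof}

\subsection{Construction of the filtration}

\begin{proposition}\label{JH}
The complex $P$ has a finite natural filtration whose quotients are
isomorphic to sheaves $L_\sV(R)$. The pairs $(\sV,R)$ are the same for
all members of $\mathfrak C$, and on a linear model $\sW$ the
isomorphisms are $N_\sW$-equivariant. Every endomorphism of the family
$P$ which commutes with the $\varphi_T$ preserves the filtration.
\end{proposition}

\begin{proof}
We construct the filtration over $M\setminus Z_{c+1}$ by induction on
$c$, starting from the empty set. Let $K$ be the restriction of $P$ to
$M\setminus Z_{c+1}$, and let $j$ be the inclusion of $M\setminus Z_c$
into this set. Suppose that $0=A_0\subset\dots\subset A_r=j^*K$ has been
constructed.

The intermediate extension is $j_{!*}=\tau_{\le c-1}Rj_*$, and it
preserves monomorphisms and epimorphisms \cite[\S1.4]{BBD}. Let
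$L=L_\sV(R)$ with $c_\sV<c$. By \eqref{depth} we have
$R^ij_*j^*L=\mc H^i(L)$ for $i\le c-1$, so $j_{!*}j^*L=L$. The long exact
sequences now show that the quasi-coherent sheaves $R^ij_*A_l$ are
coherent for $i\le c-1$. Hence each $j_{!*}A_l$ is coherent.

The largest subobject of $K$ supported on $S_c$ is
$K'=\mc H^c_{S_c}(K)[-c]$. It is coherent, by the exact sequence
\[
R^{c-1}j_*j^*K\longrightarrow\mc H^c_{S_c}(K)\longrightarrow\mc H^c(K).
\]
The quotient $K/K'$ contains $j_{!*}j^*K$ canonically, with cokernel
supported on $S_c$. We obtain a chain
\[
j_{!*}A_1\subset\dots\subset j_{!*}A_r\subset K/K'.
\]
Each map $j_{!*}A_l/j_{!*}A_{l-1}\to j_{!*}(A_l/A_{l-1})$ is an
epimorphism onto a sheaf $L_\sV(R)$, and its kernel is supported on
$S_c$.

This gives a finite filtration of $K$ in which every quotient is either
one of the previous $L_\sV(R)$ or is supported on $S_c$. All its terms
are coherent, being obtained from coherent complexes by taking cones.
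They are natural, since $Rj_*$, truncation and local cohomology commute
with flat pullback. A coherent perverse complex supported on $S_c$ has
the form $\mc F[-c]$, so Lemma \ref{stratum} completes the inductive
step. The last assertion holds because each operation used here and in
Lemma \ref{stratum} is functorial.
\end{proof}

Apply the proposition to the components of $\bE^h_Y$ of a fixed bidegree,
and add up the quotients. We get representations $R_\sV$ such that
\begin{equation}\label{ressum}
\gr R\pi_*\bE^h_Y\cong\bigoplus_\sV L_\sV(R_\sV)
\end{equation}
on every member of $\mathfrak C$. It remains to compare $R_\sV$ with
$R_\sV^{\orb}$.

\section{Equivariant Elliptic Genus}

\subsection{Characters}

On a linear model $\sV$, the cohomology groups of $R\pi_*\bE^h_Y$ and
$\bE^h_{\orb}$ in a fixed bidegree are finitely generated
$N_\sV$-equivariant $\C[V]^\Gamma$-modules. So are those of the sheaves
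$L_\sW(R)$. As $N_\sV$ contains the dilations, each irreducible
representation occurs in them with finite multiplicity. Write $\chi$ for
the alternating sum of these groups, viewed as a formal sum of
irreducibles. In each bidegree put
\[
\delta_\sV=\chi(R\pi_*\bE^h_Y)-\chi(\bE^h_{\orb}).
\]

\begin{lemma}\label{triang}
Suppose that $\delta_\sW=0$ for all linear models $\sW$ of $\sV$ with
$c_\sW<c_\sV$. Then
\[
\delta_\sV=(-1)^{c_\sV}\,[\C[V^{\wt\Gamma}]]\cdot
\big([R_\sV]-[R_\sV^{\orb}]\big).
\]
If also $\delta_\sV=0$, then $R_\sV\cong R_\sV^{\orb}$.
\end{lemma}

\begin{proof}
We use induction on $c_\sV$. Compute $\delta_\sV$ from \eqref{orbsum} and
\eqref{ressum}. The terms with $c_\sW<c_\sV$ cancel, because
$R_\sW\cong R_\sW^{\orb}$ by induction. The only other stratum is
$V^{\wt\Gamma}$, and the cohomology of $L_\sV(R)$ is
$\C[V^{\wt\Gamma}]\otimes R$ in degree $c_\sV$. This gives the formula.
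The factor $[\C[V^{\wt\Gamma}]]$ is a power series in the dilation degree
with constant term $1$, so it can be cancelled. Since $N_\sV$ is
reductive, the last assertion follows.
\end{proof}

\subsection{Modular invariance}

For $h=1$, the restriction of the next identity to a torus centralizing
$\Gamma$ is due to Waelder \cite{Wa}. We need it on every component of
$N_\sV$.

\begin{proposition}\label{delta}
For every linear model $\sV$ we have $\delta_\sV=0$ in all bidegrees.
\end{proposition}

\begin{proof}
We use induction on $n=\dim V$. The case $n=0$ is trivial.

\smallskip
\emph{Step 1: $\delta_\sV$ is finite in each bidegree.}
Suppose first that $V^{\wt\Gamma}\ne0$. By \eqref{product}, each of the
two Euler characteristics is the product of the corresponding one for
$V'$ with that of $E_{V^{\wt\Gamma}}$. So $\delta_\sV=0$ by induction.

Suppose now that $V^{\wt\Gamma}=0$. The linear model at a point $v\ne0$
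has the non-zero invariant vector $v$, so it falls under the first case.
By Lemma \ref{triang}, $\delta_\sV$ is a finite-dimensional virtual
representation. In both cases its character is a regular function on
$N_\sV$.

\smallskip
\emph{Step 2: reduction to one variable.}
Let $Z$ be the centralizer of $\wt\Gamma$ in $GL(V)$, and let $\omega$ be
a $\wt\Gamma$-invariant symplectic form. Every invariant $2$-form equals
$\omega(A\cdot,\cdot)+\omega(\cdot,A\cdot)$ for some $A\in\on{Lie}Z$, and
the same is true for any choice of $\omega$. So the orbits of $Z$ on the
connected set of invariant symplectic forms are open, and $Z$ acts
transitively. Hence every component of $N_\sV$ meets $Sp(\omega)$, and
contains an element $h'\in Sp(\omega)$ of finite order.

Put $\Delta=\langle\Gamma,h,h'\rangle$. This is a finite subgroup of
$Sp(\omega)$, and $\Delta/\Gamma$ is abelian. Let $Z_\Delta$ be its
centralizer in $GL(V)$, and let $\mathbb{T}$ be a maximal torus of
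$Z_\Delta$. The map $Z\times Z_\Delta\to h'Z$ given by
$(z,z')\mapsto zh'z'z^{-1}$ is a submersion at $(1,1)$. It follows that
the conjugates of $h'\mathbb{T}$ are dense in $h'Z$. The cocharacters
$\nu$ of $\mathbb{T}$ with positive weights on $V$ sweep out a dense
subset of $\mathbb{T}$. So it is enough to show, for each such $\nu$,
that $(h'\nu(t))^{-1}$ has trace zero on $\delta_\sV$.

We prove this with $(h,h')$ replaced by an arbitrary pair
$h_1,h_2\in\Delta$. Each $(V,\Gamma,h_1,Y)$ is a linear model of
dimension $n$, so Step 1 applies to it.

\smallskip
\emph{Step 3: the fixed point formula.}
Put $q=e^{2\pi i\tau}$, $y=e^{2\pi iz}$ and $t=e^{2\pi is}$. Let
\begin{gather*}
\theta(v)=2q^{1/8}\sin\pi v\prod_{l\ge1}
(1-q^l)(1-q^le^{2\pi iv})(1-q^le^{-2\pi iv}),\\
\Phi_{\lambda,\mu}(v,z,\tau)=e^{2\pi i\lambda z}\,
\frac{\theta(v+\lambda\tau+\mu+z)}{\theta(v+\lambda\tau+\mu)} .
\end{gather*}
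The function $\Phi_{\lambda,\mu}$ depends only on
$\lambda,\mu\in\mathbb{Q}/\Z$ and has period $1$ in $v$. The standard
transformation laws of $\theta$ give
\begin{equation}\label{laws}
\begin{aligned}
\Phi_{\lambda,\mu}(v+\tau,z,\tau)&=y^{-1}\Phi_{\lambda,\mu}(v,z,\tau),\\
\Phi_{\lambda,\mu}(v,z,\tau+1)&=\Phi_{\lambda,\lambda+\mu}(v,z,\tau),\\
\Phi_{\lambda,\mu}(v/\tau,z/\tau,-1/\tau)&=
e^{\pi i(z^2+2zv)/\tau}\,\Phi_{\mu,-\lambda}(v,z,\tau).
\end{aligned}
\end{equation}

Let $F$ run over the components of the common fixed locus of $h_1$, $h_2$
and $\nu$ on $Y$. They lie in $\pi^{-1}(0)$ and so are projective. Split
$TY|_F$ formally into lines, on which $h_1,h_2,\nu(t)$ act by
$e^{2\pi i\lambda_j},e^{2\pi i\mu_j},t^{w_j}$. Write their Chern roots as
$-2\pi ix_j$, and put
\[
Z(Y;h_1,h_2)=\sum_F\int_F\ \prod_{TF}(-2\pi ix_j)\
\prod_{j=1}^n\Phi_{\lambda_j,\mu_j}(w_js+x_j,z,\tau).
\]
Define $Z(V;g_1,g_2)$ in the same way for commuting $g_1,g_2\in\Delta$,
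and let
\[
D_{h_1,h_2}(s,z,\tau)=Z(Y;h_1,h_2)-\frac1{|\Gamma|}
\sum_{\substack{g_1\in h_1\Gamma,\ g_2\in h_2\Gamma\\ g_1g_2=g_2g_1}}
Z(V;g_1,g_2).
\]

We apply the Lefschetz formula of equivariant $K$-theory \cite{Th} to the
bundles \eqref{Eg} on $Y^{h_1}$ and on the $V^{g_1}$, weighting bidegree
$(k,p)$ by $q^k(-y)^p$. The signs $(-1)^\iota$ from the shifts of charge
and of cohomological degree cancel. Put
$\xi=q^{\lambda_j}e^{2\pi i(\mu_j+w_js+x_j)}$. Including its Todd or
normal denominator, the $j$th line contributes
\[
y^{\lambda_j}\prod_{l\ge1}
\frac{(1-yq^{l-1}\xi)(1-y^{-1}q^l\xi^{-1})}{(1-q^{l-1}\xi)(1-q^l\xi^{-1})}
=y^{1/2}\,\Phi_{\lambda_j,\mu_j}(w_js+x_j,z,\tau).
\]
Therefore, with $\delta$ taken for the model $(V,\Gamma,h_1,Y)$,
\begin{equation}\label{trace}
\sum_{k,p}q^k(-y)^p\on{Tr}\big((h_2\nu(t))^{-1},\delta_{k,p}\big)
=y^{n/2}D_{h_1,h_2}.
\end{equation}

Let $d>0$ be the sum of the weights of $\nu$ on $V$. The volume form of
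$V$ trivializes $K_Y$, so $\sum w_j=d$ and $\sum x_j=0$ on every $F$.
Also, the integral over $F$ is unchanged if the $x_j$ inside the
functions $\Phi$ are all multiplied by the same constant. Hence
\eqref{laws} gives
\begin{equation}\label{Dlaws}
\begin{aligned}
D_{h_1,h_2}(s+\tau,z,\tau)&=y^{-d}D_{h_1,h_2}(s,z,\tau),\\
D_{h_1,h_2}(s,z,\tau+1)&=D_{h_1,h_1h_2}(s,z,\tau),\\
D_{h_1,h_2}(s/\tau,z/\tau,-1/\tau)&=
e^{\pi i(nz^2+2dzs)/\tau}D_{h_2,h_1^{-1}}(s,z,\tau).
\end{aligned}
\end{equation}
Each $D_{h_1,h_2}$ also has period $1$ in $s$.

\smallskip
\emph{Step 4: there are no poles.}
Let $m>0$ be divisible by $|\Delta|w$ for every non-zero weight $w$ that
occurs above. The possible poles of the functions $D=D_{h_1,h_2}$ are the
divisors $s=\alpha+\beta\tau$ with $\alpha,\beta\in\frac1m\Z$.

Consider the region $|q|^{1/m}<|t|<|q|^{-1/m}$. The product formula shows
that, for large $r$, the function $(1-t^m)^rD$ is holomorphic there in
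$t$ and $q^{1/m}$, including at $q=0$. By \eqref{trace} and Step 1, each
of its Taylor coefficients in $q^{1/m}$ is $(1-t^m)^r$ times a Laurent
polynomial in $t$. So $D$ is holomorphic in this region, and has no pole
with $\beta=0$.

This holds for all pairs $h_1,h_2$. By \eqref{Dlaws}, the group
$SL_2(\Z)$ permutes the functions $D_{h_1,h_2}$ up to invertible
holomorphic factors. It acts linearly on the labels $(\alpha,\beta)$, and
moves any rational label to one with $\beta=0$. Hence every $D$ is entire
in $s$. Its Fourier coefficients $D_l$ satisfy $(q^l-y^{-d})D_l=0$, by
the first line of \eqref{Dlaws}. Since $d\ne0$, they vanish for generic
$z$. Thus $D=0$, and \eqref{trace} finishes the proof.
\end{proof}

\section{The Chiral McKay Correspondence}

\subsection{Realization of the twisted sectors}

We can now prove the main result.

\begin{theorem}\label{main}
Let $(X,G,h,Y)$ be a resolved orbifold. In each bidegree the complexes
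$R\pi_*\bO^h_Y$, $R\pi_*\bE^h_Y$ and $\bO^h_{\orb}$ are perverse sheaves
of vector spaces on $X/G$. They have finite filtrations by perverse
subsheaves such that
\[
\gr R\pi_*\bO^h_Y\;\cong\;\gr R\pi_*\bE^h_Y\;\cong\;\bE^h_{\orb}
\;\cong\;\gr\bO^h_{\orb}.
\]
If $X$ is flat, then $\gr R\pi_*\bO^h_Y\cong\bO^h_{\orb}$.
\end{theorem}

Here $\gr$ means the direct sum of the successive quotients.

\begin{proof}
By Proposition \ref{delta} and Lemma \ref{triang} we have
$R_\sV\cong R_\sV^{\orb}$ for every $\sV$. So \eqref{orbsum} and
\eqref{ressum} give $\gr R\pi_*\bE^h_Y\cong\bE^h_{\orb}$.

Apply $R\pi_*$ to the filtration of $\bO^h_Y$ from Section \ref{filt}.
The direct images of its quotients are perverse by Lemma \ref{push}.
Hence so are the direct images of its terms, and the resulting triangles
are short exact sequences of perverse sheaves. Refining this filtration
by Proposition \ref{JH} gives the first isomorphism.

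In the same way, apply the exact functor $(\rho_*\,\cdot\,)^G$ to the
filtration of $\bigoplus_g\bO^g_X$. The quotients add up to
$\bE^h_{\orb}$, which is perverse by \eqref{orbsum}. This filtration
splits when $X$ is flat.
\end{proof}

\subsection{Cohomology}

From now on $h=1$. For projective $X$ and a bigraded complex $K$ as
above, put
\[
\mc P(K)=\sum_{j,k,p}\dim\mathbb{H}^j(K_{k,p})\,u^jq^ky^p .
\]
Up to signs and normalization, $\mc P(E_Y)$ is the Hodge-elliptic genus
of \cite{KT}, and $\mc P(\Och_Y)$ is the chiral Hodge-elliptic genus of
\cite{We}. Write $A\preceq B$ if $B-A$ is $(1+u)$ times a series whose
coefficients are non-negative integers.

\begin{corollary}\label{ss}
In each bidegree there is a spectral sequence converging to
$H^*(Y,\Och_Y)$, whose first term in total degree $j$ is
\[
\bigoplus_{[g]}\Big(\bigoplus_\alpha
H^{j-\iota(g,\alpha)}(X^g_\alpha,E^g_\alpha)\Big)^{C(g)}.
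\]
If $X$ is flat, this term is $\mathscr{H}^j$. If $X$ is projective, then
\[
\mc P(\Och_Y)\preceq\mc P(E_Y)\preceq\mc P(\bE_{\orb}).
\]
\end{corollary}

\begin{proof}
Take the hypercohomology spectral sequences of the filtrations in Theorem
\ref{main} and Section \ref{filt}. Each differential removes spaces of
equal dimension from two adjacent degrees.
\end{proof}

Setting $u=-1$ gives the equality of the elliptic genus of $Y$ with the
orbifold elliptic genus. The flat case includes the generalized Kummer
varieties of an abelian surface $A$. It also includes the Hilbert schemes
of the Kummer surface of $A$, which resolve $A^n/(\Z_2\wr S_n)$.

\begin{example}
The spectral sequence need not degenerate, so one cannot drop $\gr$ from
Theorem \ref{main}. Let $Y$ be the Kummer surface of $A$, and take
$(k,p)=(1,1)$. On a symplectic surface this component of $E$ is
$(T\otimes T)^{\oplus2}\oplus T^{\oplus2}$. On $Y$ the bundles $T$ and
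$\on{Sym}^2T$ have only first cohomology, of dimensions $20$ and $90$. So
the coefficient of $qy$ in $\mc P(E_Y)$ is $2+220u+2u^2$.

On the orbifold the untwisted sector contributes $8+8u+8u^2$, and each of
the $16$ fixed points contributes $14u$. The total is $8+232u+8u^2$, and
the difference is $6(1+u)^2$.
\end{example}

\subsection{Hilbert schemes}

\begin{corollary}\label{hilb}
Let $S$ be a smooth projective surface, and put
$d(j,k,p)=\dim H^j(S,E_{S,k,p})$. Define series $\mc P_n$ by
\[
\sum_{n\ge0}\mc P_n\,t^n=\prod_{m\ge1}\ \prod_{j,k,p}
\Big(1-(-1)^{j+p}\,t^m\,u^{j+m-1}q^ky^{p+m-1}\Big)^{-(-1)^{j+p}d(j,mk,p)},
\]
where $j,k\in\Z_{\ge0}$ and $p\in\Z$. Then for every $n$,
\[
\mc P(\Och_{S^{[n]}})\preceq\mc P(E_{S^{[n]}})\preceq\mc P_n .
\]
\end{corollary}

\begin{proof}
The Hilbert--Chow morphism is a projective crepant resolution of the
$n$th symmetric power of $S$, and the stabilizers preserve sums of area
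forms. So it suffices to show that $\mc P(\bE_{\orb})=\mc P_n$. This is
the count of \cite{DMVV,KT}.

For an $m$-cycle $g$ acting on $S^m$, the fixed locus is $S$, and
$T_{l/m}\cong TS$ for $0\le l<m$. Thus $\iota=m-1$, and \eqref{Eg} is
$y^{m-1}E_S$ with $q$ replaced by $q^{1/m}$. The $g$-invariants are the
terms of integral conformal weight. For a general permutation we take the
exterior product over its cycles. The centralizer also permutes cycles of
equal length, and the invariants under these permutations are the
symmetric powers in the super sense, with parity $j+p$. Summing over
cycle types gives the product.
\end{proof}

At $u=-1$ the inequalities become equalities. After the substitution
$y\mapsto-y$ we obtain the formula conjectured in \cite{DMVV} and proved
in \cite{BL}.

\subsection{Superconformal structure}

Suppose that $X$ is an abelian variety and that $G$ preserves its volume
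form. Then the topological $N=2$ algebra $\mathfrak n$ acts on
$H^j(Y,\Och_Y)$ and on $\mathscr{H}^j$, with the same central charge
\cite{MSV,FS}.

\begin{corollary}
Under these assumptions, every simple $\mathfrak n$-module occurs as a
composition factor of $H^j(Y,\Och_Y)$ at most as often as it occurs in
$\mathscr{H}^j$.
\end{corollary}

\begin{proof}
A simple module of positive energy with finite-dimensional weight spaces
is determined by its lowest conformal weight and the lowest charge in
that weight. So the characters of such modules are linearly independent,
and multiplicities are determined by characters.

In volume preserving formal coordinates the generating fields of
$\mathfrak n$ are given by the formulas of \cite[\S3.2]{FS}. These are
$GL_n$-invariant and do not involve $b_0$. Hence $\mathfrak n$ preserves
the filtration of Section \ref{filt}, and acts on $E_Y$ through
$GL_n$-invariant endomorphisms of the fiber. It is therefore enough to
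bound the multiplicities in $H^j(Y,E_Y)$.

Fix $K$, and consider the part of the fiber of conformal weight $\le K$.
Let $\mc A$ be the algebra of operators on it generated by the components
of elements of $U(\mathfrak n)$ between its bidegrees. This algebra is
finite-dimensional and acts faithfully. So its simple modules are
truncations of simple $\mathfrak n$-modules, and their multiplicities are
again determined by characters.

By Proposition \ref{JH}, $\mc A$ preserves the filtration of
$R\pi_*E_{Y,\le K}$, and so acts on its spectral sequence. Thus the
multiplicities in $H^j(Y,E_{Y,\le K})$ are bounded by those in the first
term. By Lemma \ref{triang} and Proposition \ref{delta}, that term has
the character of $\mathscr{H}^j_{\le K}$. As $K$ is arbitrary, the
corollary follows.
\end{proof}

\begin{thebibliography}{DMVV}

\bibitem[AB]{AB} D. Arinkin, R. Bezrukavnikov, \emph{Perverse coherent
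sheaves}, Mosc. Math. J. \textbf{10} (2010), 3--29.

\bibitem[Be]{Be} A. Beauville, \emph{Symplectic singularities}, Invent.
Math. \textbf{139} (2000), 541--549.

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne,
\emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[Bez]{Bez} R. Bezrukavnikov, \emph{Quasi-exceptional sets and
equivariant coherent sheaves on the nilpotent cone}, Represent. Theory
\textbf{7} (2003), 1--18.

\bibitem[BL]{BL} L. Borisov, A. Libgober, \emph{McKay correspondence for
elliptic genera}, Ann. of Math. \textbf{161} (2005), 1521--1569.

\bibitem[DMVV]{DMVV} R. Dijkgraaf, G. Moore, E. Verlinde, H. Verlinde,
\emph{Elliptic genera of symmetric products and second quantized
strings}, Comm. Math. Phys. \textbf{185} (1997), 197--209.

\bibitem[Du]{Du} I. Dumanski, \emph{Perverse coherent sheaves on
symplectic singularities}, arXiv:2510.22541.

\bibitem[FS]{FS} E. Frenkel, M. Szczesny, \emph{Chiral de Rham complex
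and orbifolds}, J. Algebraic Geom. \textbf{16} (2007), 599--624.

\bibitem[GS]{GS} L. G\"ottsche, W. Soergel, \emph{Perverse sheaves and
the cohomology of Hilbert schemes of smooth algebraic surfaces}, Math.
Ann. \textbf{296} (1993), 235--245.

\bibitem[IR]{IR} Y. Ito, M. Reid, \emph{The McKay correspondence for
finite subgroups of $SL(3,\C)$}, in: Higher-dimensional complex varieties
(Trento, 1994), de Gruyter, 1996, 221--240; arXiv:alg-geom/9411010.

\bibitem[KT]{KT} S. Kachru, A. Tripathy, \emph{The Hodge-elliptic genus,
spinning BPS states, and black holes}, Comm. Math. Phys. \textbf{355}
(2017), 245--259.

\bibitem[Ka]{Ka} D. Kaledin, \emph{McKay correspondence for symplectic
quotient singularities}, Invent. Math. \textbf{148} (2002), 151--175.

\bibitem[KM]{KM} J. Koll\'ar, S. Mori, \emph{Birational geometry of
algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[Li]{Li} K. Liu, \emph{On elliptic genera and theta-functions},
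Topology \textbf{35} (1996), 617--640.

\bibitem[MSV]{MSV} F. Malikov, V. Schechtman, A. Vaintrob, \emph{Chiral
de Rham complex}, Comm. Math. Phys. \textbf{204} (1999), 439--473.

\bibitem[So]{So} B. Song, \emph{Chiral Hodge cohomology and Mathieu
moonshine}, arXiv:1705.04060.

\bibitem[Th]{Th} R. Thomason, \emph{Une formule de Lefschetz en
$K$-th\'eorie \'equivariante alg\'ebrique}, Duke Math. J. \textbf{68}
(1992), 447--462.

\bibitem[Wa]{Wa} R. Waelder, \emph{Equivariant elliptic genera and local
McKay correspondences}, Asian J. Math. \textbf{12} (2008), 251--284.

\bibitem[We]{We} K. Wendland, \emph{Hodge-elliptic genera and how they
govern K3 theories}, Comm. Math. Phys. \textbf{368} (2019), 187--221.

\end{thebibliography}

\end{document}
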